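\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage[top=2.5cm,bottom=2.7cm,left=2.8cm,right=2.8cm]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sp}{Sp}
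\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Ho}{\mathrm H}
\newcommand{\G}{\Gamma}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ov}{\overline}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sur}{\textup{(Sur$_p$)}}
\newcommand{\Fin}{\textup{(Fin)}}
\newcommand{\Odd}{\textup{(Odd)}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The period and index of a torsor under an abelian variety]
{The period and index of a torsor under\\ an abelian variety over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cassels proved that the period and the index of a class in the
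Tate--Shafarevich group of an elliptic curve coincide. For an abelian variety
$A$ of dimension $g$, the known bounds for the index grow exponentially with $g$.

Assuming the finiteness of Tate--Shafarevich groups, we show that the period
equals the index in every dimension, provided that $A$ is principally polarized,
the period is odd, the Galois representation modulo each prime dividing the
period is surjective, and $A$ has odd rank over some quadratic extension.
Under similar hypotheses we bound the index of a torsor that need not be locally
trivial in terms of its period and its local indices, independently of $g$.

By the same method we prove, again conditionally, the Hasse principle for the
generalized Kummer variety of a $p$-covering of $A$, where $p$ is an odd prime.
When $g=2$, this is a hyperk\"ahler variety of dimension $2p-2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

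Let $A$ be an abelian variety of dimension $g$ over a field $K$, and let
$\xi\in\Ho^1(K,A)$. The {\em period} $\per(\xi)$ is the order of $\xi$.
The {\em index} $\ind(\xi)$ is the greatest common divisor of the degrees of
those finite extensions of $K$ over which $\xi$ vanishes; we say that such an
extension {\em splits} $\xi$. Lang and Tate \cite{LT} showed that
\begin{equation}\label{e:LT}
\per(\xi)\ \big|\ \ind(\xi)\ \big|\ \per(\xi)^{2g}.
\end{equation}

Now let $K$ be a number field. A connected algebraic $K$-group is an extension
of an abelian variety by a linear group. For reductive groups, Borovoi and
Reichstein \cite{BR} defined the period of a cohomology class and proved that it
equals the index whenever the algebraic fundamental group is split. Their theorem
holds in all dimensions and extends the classical equality of period and index
for central simple algebras. For abelian varieties, the model result is
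due to Cassels \cite{Cassels4}: if $g=1$ and $\xi$ lies in the Tate--Shafarevich
group $\Sha(A/K)$, then $\per(\xi)=\ind(\xi)$. Local triviality cannot be
dropped; see \cite{Cassels5} and \cite{CS}. In this paper we study the
following question.

\begin{question}\label{q:main}
Let $A$ be an abelian variety over a number field $K$, and let
$\xi\in\Sha(A/K)$. When can $\ind(\xi)$ be bounded in terms of $\per(\xi)$,
independently of $\dim A$? When is $\ind(\xi)=\per(\xi)$?
\end{question}

Cassels' argument produces an effective divisor of degree $\per(\xi)$ on the
torsor. In dimension $g$ one has to intersect $g$ divisors to obtain a
zero-cycle. Along these lines, Clark \cite{Clark} obtained bounds of the
shape $g!\cdot\per(\xi)^g$ for principally polarized abelian varieties, under
additional hypotheses. We shall construct splitting fields in a different way.

From now on, $A$ is a principally polarized abelian variety of dimension
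$g\ge2$ over a number field $K$, and $p$ denotes an odd prime. We consider three
conditions.
\begin{enumerate}
\item[\Fin] The group $\Sha(A/L)$ is finite for every finite extension $L/K$.
\item[\Sur] The homomorphism $\Gal(\ov K/K)\to\GSp(A[p])$ is surjective.
\item[\Odd] The group $A(F)$ has odd rank for some quadratic extension $F/K$.
\end{enumerate}
Condition \Fin{} is the Tate--Shafarevich conjecture for $A$. It is not known in
general, and all the results below except Theorem \ref{thm.main4} depend on it.

\begin{theorem}[Theorem \ref{t:per=ind}]\label{thm.main1}
Assume \Fin{} and \Odd. Let $\xi\in\Sha(A/K)$ be a class of odd period $n$, and
assume \Sur{} for every prime $p$ dividing $n$. Then $\xi$ is split by an
extension of degree $n$ with solvable Galois closure. In particular,
$\per(\xi)=\ind(\xi)$.
\end{theorem}

Condition \Odd{} can usually be checked at a single place.

\begin{definition}\label{d:parity}
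A place $v$ of $K$ is a {\em parity place} for $A$ if either
\begin{enumerate}
\item[(a)] $v$ is real and $g$ is odd, or
\item[(b)] $v$ is finite and does not divide $2$, the reduction of $A$ at $v$ is
semistable of odd toric rank, and the geometric component group of the N\'eron
model at $v$ has odd order.
\end{enumerate}
\end{definition}

By work of Morgan, \Fin{} and the existence of a parity place imply \Odd;
see Corollary \ref{c:odd}.

\begin{example}
Let $A$ be the Jacobian of a curve with a semistable model whose fibre at some
odd place is irreducible, with one node at which the model is regular.
This place is a parity place. If moreover $\mathrm{End}_{\ov K}A=\Z$, then
\Sur{} holds for almost all $p$ by Hall \cite{Hall}. Surjectivity for all odd $p$
is the typical behavior in families with full monodromy; see \cite{LSTX}.
For instance, Zywina \cite{Zywina} gives a Jacobian of dimension $3$ over $\Q$
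that satisfies \Sur{} for every $p$, and the real place is a parity place for it.
\end{example}

For torsors that are not locally trivial, we show that the dependence on $g$
in \eqref{e:LT} comes entirely from local fields.

\begin{theorem}[Theorem \ref{t:general}]\label{thm.main2}
Assume \Fin. Let $\xi\in\Ho^1(K,A)$ be a class of odd period that vanishes at
some parity place, and assume \Sur{} for every prime $p$ dividing $\per(\xi)$.
Then
\[ \ind(\xi)\ \big|\ \per(\xi)\cdot\lcm_v\ind(\xi_v),\]
where $\xi_v\in\Ho^1(K_v,A)$ denotes the localization of $\xi$ at $v$.
\end{theorem}

To motivate our next result, we recall the geometry behind Cassels' theorem.
A class $c\in\Ho^1(K,A[p])$ defines a torsor $Y_c$ under $A$ and a summation
map $\mathrm{Sym}^pY_c\to A$. The {\em generalized Kummer variety} $\Kum_c$ is a
smooth projective model of the fibre of this map over $0$; see
Construction \ref{con:Kum}. For an elliptic curve this fibre is a Severi--Brauer
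variety, and Cassels' theorem follows from the Hasse principle for it; see
\cite{ONeil}. For $g=2$, one can take for $\Kum_c$ a twisted form of Beauville's
hyperk\"ahler variety of dimension $2p-2$; see \cite{Beauville}.

\begin{theorem}[Theorem \ref{t:Hasse}]\label{thm.main3}
Assume \Fin{} and \Sur. Let $c\in\Ho^1(K,A[p])$ be nonzero, and assume that
$Y_c(K_{v_0})\ne\varnothing$ for some parity place $v_0$. If $v_0$ is real,
assume also that $p\equiv3\pmod4$. If $\Kum_c(K_v)\neq\varnothing$ for every
place $v$, then $\Kum_c(K)$ is Zariski dense in $\Kum_c$.
\end{theorem}

This yields a criterion for a torsor of period $p$ to have a closed point of
degree $p$; see Corollary \ref{c:criterion}. Finally, here is the unconditional
statement that underlies Theorem \ref{thm.main1}.

\begin{theorem}[Theorem \ref{t:divisible}]\label{thm.main4}
Assume \Sur. Suppose that $\Sel_{p^\infty}(A/F)$ has odd corank for some
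quadratic extension $F/K$ not contained in $K(\mu_p)$. Then for every
$\xi\in\Sha(A/K)$ of period $p^n$ there is an extension $L/K$ of degree dividing
$p^n$, with solvable Galois closure, such that $\xi_L$ lies in the maximal
divisible subgroup of $\Sha(A/L)$.
\end{theorem}

Our strategy is that of Swinnerton-Dyer: one twists an abelian variety until its
Selmer group is generated by the given class, and then appeals to the
Cassels--Tate pairing. For $p=2$, using quadratic twists, it was applied to Kummer
varieties by Skorobogatov and Swinnerton-Dyer \cite{SSD}, Harpaz and Skorobogatov
\cite{HS}, and Morgan \cite{Morgan2}. These are the closest predecessors of
Theorem \ref{thm.main3}, and they also give conditional results on the index of
classes of period $2$. Some of them have recently become unconditional for products of
elliptic curves over $\Q$; see \cite{CTS}.

For odd $p$, a twist of $A$ by a cyclic extension of degree $p$ is not in general
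forced by parity to have rational points. We use instead extensions of degree $p$
whose Galois group is a subgroup of even order of the affine group of $\Fp$.
The twists, their Selmer structures, and the parity phenomenon in the dihedral case are
due to Mazur and Rubin \cite{MR1}. Our auxiliary primes are modelled on those of
Kolyvagin \cite{Kolyvagin} and of \cite{MR2}. For elliptic curves over $\Q$,
\c{C}iperiani and Wiles \cite{CW} used Kolyvagin's classes to split elements of $\Sha$
over solvable extensions. The main new step here is Proposition \ref{p:shrink}.
The Selmer group decomposes into as many as $p-1$ eigenspaces, and we show that
one auxiliary prime can move a dimension from any eigenspace to the adjacent one.
This allows us to shrink the Selmer group while prescribing arbitrary local
extensions of degree $p$.

\begin{remark}
The rational points that we construct are forced by parity, and we do not know how
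to dispense with \Odd. Nor do we treat even periods or small Galois images.
Question \ref{q:main} is not settled here in those cases.
\end{remark}

The paper is organized as follows. In Section \ref{s:twists} we introduce affine
twists of $A$ and relate them to generalized Kummer varieties. Their Selmer groups
are defined in Section \ref{s:Selmer}. In Section \ref{s:CT} we show that a
one-dimensional Selmer group comes from a divisible group. Sections \ref{s:primes}
and \ref{s:shrink} are devoted to constructing twists with one-dimensional Selmer
group. In Section \ref{s:parity} we recall Morgan's results on parity.
Theorems \ref{thm.main1}, \ref{thm.main2} and \ref{thm.main4} are proved in
Section \ref{s:index}, and Theorem \ref{thm.main3} in Section \ref{s:Hasse}.

\subsection*{Notation}
The absolute Galois group of a field $k$ is denoted by $\G_k$. We write $V=A[p]$,
and $\omega\colon\G_K\to\Fp^\times$ for the cyclotomic character, which is the
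multiplier of the action on $V$. Dimensions of Selmer groups and cohomology groups
are taken over $\Fp$. For a finite set of places $S$, we write $K_S$ for the maximal
extension of $K$ unramified outside $S$.

In Sections \ref{s:twists}--\ref{s:shrink} we assume \Sur. Since $g\ge2$ and $p$ is
odd, the group $\Sp(V)$ is perfect. Hence {\em for every solvable Galois extension
$K'/K$, the image of $\G_{K'}$ contains $\Sp(V)$}. In particular, $V$ is an
absolutely irreducible $\G_{K'}$-module.

\section{Affine twists and generalized Kummer varieties}\label{s:twists}

Let $k$ be a field containing $K$, and let $\Aff$ be the group of permutations
$x\mapsto ux+t$ of $\Fp$. A continuous homomorphism $\rho\colon\G_k\to\Aff$ has the form
\[\rho(\gamma)(x)=\psi(\gamma)x+\chi(\gamma),\]
where $\psi\colon\G_k\to\Fp^\times$ is a character and $\chi$ is a cocycle with
values in $\Fp(\psi)$. Changing $\chi$ by a coboundary conjugates $\rho$ by a
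translation, and replaces all the objects below by isomorphic ones. We therefore write
$\rho=(\psi,\chi)$ with $\chi\in\Ho^1(k,\Fp(\psi))$.

\begin{construction}\label{con:B}
Let $E_\rho$ be the \'etale $k$-algebra of degree $p$ corresponding to the
$\G_k$-set $\Fp$. It is a field if and only if $\chi\ne0$. Let $R_\rho$ be the Weil
restriction of $A$ from $E_\rho$ to $k$. Its geometric points are the maps
$b\colon\Fp\to A(\ov k)$, with Galois action
\begin{equation}\label{e:action}
(\gamma b)(x)=\gamma\big(b(\rho(\gamma)^{-1}x)\big).
\end{equation}
The {\em affine twist} $B_\rho$ is the kernel of the homomorphism
$R_\rho\to A$, $b\mapsto\sum_xb(x)$. It is a $k$-form of $A^{p-1}$.
We embed $A$ in $R_\rho$ as the constant maps. Then $A\cap B_\rho=V$.
\end{construction}

\begin{construction}\label{con:Kum}
Let $c\in\Ho^1(k,V)$, and choose a cocycle representing it. The torsor $Y_c$ has
$Y_c(\ov k)=A(\ov k)$, with Galois action $\gamma*y=\gamma y+c(\gamma)$.
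Since $pc(\gamma)=0$, the sum of $p$ points defines a $k$-morphism $Y_c^p\to A$.

Let $\Kum_c^\circ$ be the variety of unordered $p$-tuples of distinct points of $Y_c$
with sum $0$. It is smooth and geometrically integral. We let $\Kum_c$ be any smooth
projective model of it. Over a local field, $\Kum_c$ has a rational point if and only
if $\Kum_c^\circ$ has one, by the implicit function theorem.

Let $Z_{c,\rho}$ be the variety of maps $y\colon\Fp\to Y_c$ with sum $0$, the Galois
action being given by the analogue of \eqref{e:action}. It is a torsor under $B_\rho$,
whose class is the image of $c$ under $\Ho^1(k,V)\to\Ho^1(k,B_\rho)$.
Sending an injective map $y$ to its image gives a dominant rational map
\begin{equation}\label{e:dominant}
Z_{c,\rho}\dashrightarrow\Kum_c.
\end{equation}
\end{construction}

\begin{lemma}\label{l:local-points}\
\begin{enumerate}
\item[\rm(a)] If $Y_c(k)\neq\varnothing$, then $Z_{c,\rho}(k)\ne\varnothing$ for
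$\rho=(\psi,0)$ and any $\psi$.
\item[\rm(b)] Let $k$ be a non-archimedean local field. Suppose that
$Y_c(k)=\varnothing$ and $\Kum_c(k)\neq\varnothing$. Then
$Z_{c,\rho}(k)\ne\varnothing$ for some $\rho=(\psi,\chi)$. If the residue
characteristic is not $p$, then one can take $\psi=1$ or $\psi=\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $y_0\in Y_c(k)$, and let $s\in A(k)$ be the sum of $(y_0,\dots,y_0)$.
Put $y(0)=y_0-s$, and $y(x)=y_0$ for $x\ne0$. Since $\rho(\G_k)$ fixes $0$, this is a
$k$-point of $Z_{c,\rho}$.

(b) A $k$-point of $\Kum_c^\circ$ is a Galois-stable set of $p$ points of $Y_c$ with
sum $0$. The class of $Y_c$ has order $p$, so $Y_c$ has no closed point of degree
less than $p$. Thus $\G_k$ acts transitively on this set. It acts through a solvable
group, and by a theorem of Galois we can label the points by $\Fp$ so that the action is
given by a homomorphism $\rho\colon\G_k\to\Aff$. The labelling is a $k$-point of
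$Z_{c,\rho}$. If the residue characteristic is not $p$, then the field $E_\rho$ is
either unramified or generated by a $p$-th root of a uniformizer. Accordingly $\psi=1$
or $\psi=\omega$.
\end{proof}

\begin{lemma}\label{l:simple}
Let $\rho=(\psi,\chi)\colon\G_K\to\Aff$ with $\chi\neq0$. Then $B_\rho$ is simple over $K$.
\end{lemma}

\begin{proof}
The rational $p$-adic Tate module of $B_\rho$ is $V_p(A)\otimes I$, where $I$ is the space
of functions $\Fp\to\Q_p$ with sum $0$. The group $\ker\rho$ acts trivially on $I$.
It acts absolutely irreducibly on $V$, and hence on $V_p(A)$. It follows that every
$\G_K$-stable subspace of $V_p(A)\otimes I$ has the form $V_p(A)\otimes J$, with $J$
stable under $\rho(\G_K)$. This group contains the translations, which act
irreducibly on $I$ because the $p$-th cyclotomic polynomial is irreducible over $\Q_p$.
\end{proof}

\section{The Selmer group of an affine twist}\label{s:Selmer}

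In Sections \ref{s:Selmer}--\ref{s:shrink} we fix a character
$\psi\colon\G_K\to\Fp^\times$ of {\em even} order $e$. Let $F/K$ be the cyclic extension
of degree $e$ that it cuts out, and let $\Delta=\Gal(F/K)$. We assume that
\begin{equation}\label{e:disjoint}
F\cap K(\mu_p)=K.
\end{equation}

Let $\rho=(\psi,\chi)$ and $B=B_\rho$. The formula $(\zeta b)(x)=b(x-1)$ defines an
automorphism $\zeta$ of $B_F$ with $1+\zeta+\dots+\zeta^{p-1}=0$. Thus the ring of
cyclotomic integers $\cO=\Z[\zeta]$ acts on $B_F$, and
\begin{equation}\label{e:semilinear}
\gamma\zeta\gamma^{-1}=\zeta^{\psi(\gamma)}\quad\ \text{for}\ \,\gamma\in\G_K.
\end{equation}
We write $a\mapsto\bar a$ for complex conjugation on $\cO$, and put $\pi=\zeta-\zeta^{-1}$.
Then $\bar\pi=-\pi$, the element $\pi$ generates the prime of $\cO$ above $p$, and $B[\pi]=V$.

Let $\lambda\colon B\to B^\vee$ be the restriction of the product polarization of $R_\rho$.
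It is defined over $K$.

\begin{lemma}\label{l:mu}
There is an $F$-isomorphism $\mu\colon B_F\to B_F^\vee$ with $\lambda=\mu\pi$.
For $a\in\cO$ we have $a^\vee\lambda=\lambda\bar a$ and $a^\vee\mu=\mu\bar a$.
\end{lemma}

\begin{proof}
The product polarization is principal and identifies $B^\vee$ with $R_\rho/A$.
So $\ker\lambda=A\cap B=\ker\pi$, which gives $\mu$. Since $\zeta$ preserves the
polarization, $a^\vee\lambda=\lambda\bar a$. The last formula follows by cancelling $\pi$.
\end{proof}

\begin{definition}
For a place $w$ of $F$, put
\[\Lambda_w(\rho)=\ker\big[\Ho^1(F_w,V)\to\Ho^1(F_w,B_\rho)\big].\]
This is the image of $B_\rho(F_w)/\pi$ under the Kummer map. We denote by $\Sel(\rho)$ the
group of classes in $\Ho^1(F,V)$ whose localization lies in $\Lambda_w(\rho)$ for all $w$.
It is the $\pi$-Selmer group of $B_\rho$ over $F$. We denote by $\Lambda_w^0$ the usual Kummer
image of $A(F_w)/p$.
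\end{definition}

The inclusion $V\subset B_\rho$ is defined over $K$, so $\Delta$ acts on $\Sel(\rho)$.
As $e$ divides $p-1$, we have a decomposition
\[\Sel(\rho)=\bigoplus_{i\in\Z/e\Z}\Sel(\rho)_i\,,\]
where the subscript $i$ denotes the eigenspace for $\psi^i$. We identify $\Ho^1(K,V)$ with
$\Ho^1(F,V)_0$.

The Weil pairing and the cup product give a nondegenerate symmetric bilinear form on
$\Ho^1(F_w,V)$, invariant under the decomposition group of $w$. We call a subspace
{\em Lagrangian} if it is its own orthogonal complement. The following facts are essentially
contained in \cite[Sections 4 and 5]{MR1}; we include the short proofs.

\begin{lemma}\label{l:conditions}\
\begin{enumerate}
\item[\rm(a)] The subspaces $\Lambda_w(\rho)$ and $\Lambda_w^0$ are Lagrangian.
\item[\rm(b)] If $\chi$ is trivial at $w$, then $\Lambda_w(\rho)=\Lambda_w^0$.
\end{enumerate}
Suppose that $w\nmid p\infty$ and that $A$ has good reduction at $w$.
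\begin{enumerate}
\item[\rm(c)] If $\chi$ is unramified at $w$, then
$\Lambda_w(\rho)=\Lambda_w^0=\Ho^1_\ur(F_w,V)$.
\item[\rm(d)] If $\chi$ is ramified at $w$, then $\Lambda_w(\rho)\cap\Ho^1_\ur(F_w,V)=0$.
\item[\rm(e)] If the Frobenius at $w$ acts on $V$ as $-1$, then $\Ho^1(F_w,V)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Tate's local duality for abelian varieties \cite[Corollary I.3.4]{Milne}, the Kummer
images for $\pi$ and $\pi^\vee$ are exact annihilators of each other. The isomorphism $\mu$
carries $-\pi$ to $\pi^\vee$. So $\Lambda_w(\rho)$ is its own annihilator for the form
induced by some perfect $\G_F$-equivariant pairing $V\times V\to\mu_p$. By Schur's lemma, this
pairing is a nonzero multiple of the Weil pairing. The case of $\Lambda_w^0$ is local duality for $A$.

(b) Over $F_w$ we have $B\cong A^{p-1}$, with $V$ embedded diagonally.

(c) Both $A$ and $B$ have good reduction at $w$, and the isogenies $p$ and $\pi$ have degree
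prime to the residue characteristic.

(d) Since $w\nmid p$, every class in $B(F_w)/\pi$ is represented by a point $v$ of $p$-power
order. An element $\sigma$ of the inertia group acts on $B[p^\infty]$ as $\zeta^{\chi(\sigma)}$.
Choose $\sigma$ with $\chi(\sigma)\ne0$. As $\sigma$ fixes $v$, we have $v\in V$. If $\pi b=v$,
then the Kummer cocycle of $v$ takes the value $(\zeta^{\chi(\sigma)}-1)b$ at $\sigma$.
This is a unit times $v$. Thus the cocycle is ramified unless $v=0$.

(e) By local duality and the Euler characteristic formula,
$\dim\Ho^1(F_w,V)=2\dim\Ho^0(F_w,V)$.
\end{proof}

For a place $v$ of $K$ and $\rho_v=(\psi|_{\G_{K_v}},\chi_v)$, put
\[\delta_v(\rho_v)=\sum_{w|v}\dim\Lambda_w^0\big/\big(\Lambda_w^0\cap\Lambda_w(\rho_v)\big).\]
This integer depends only on $e$ and on $\rho_v$. It vanishes if $\chi_v=0$.

\begin{lemma}[Mazur and Rubin]\label{l:parity}\
\begin{enumerate}
\item[\rm(a)] $\dim\Sel(\rho)\equiv\dim\Sel_p(A/F)+\sum_v\delta_v(\rho_v)\pmod2$.
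\item[\rm(b)] $\dim\Sel_p(A/F)\equiv\operatorname{corank}\Sel_{p^\infty}(A/F)\pmod2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (a) is \cite[Theorem 1.4]{MR1}, applied to the two self-dual Selmer structures of
Lemma \ref{l:conditions}(a). Assertion (b) holds because $A(F)[p]=0$ and the Cassels--Tate
pairing of $A$ is alternating on the $p$-primary part; see \cite[Proposition 2.1]{MR1}.
\end{proof}

\section{Selmer groups of dimension one}\label{s:CT}

We keep the notation of Section \ref{s:Selmer}. The Cassels--Tate pairing
\[\langle\ ,\ \rangle\colon\Sha(B/F)\times\Sha(B^\vee/F)\to\Q/\Z\]
becomes perfect after dividing by the maximal divisible subgroups. It is functorial in $B$ and
invariant under $\Delta$. Moreover, $\langle x,\lambda y\rangle=-\langle y,\lambda x\rangle$.
See \cite[Section I.6]{Milne}, \cite{Flach} and \cite{PS}.

The next lemma is a special case of a parity theorem of Mazur and Rubin
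\cite[Appendix A]{MR1}. It is the reason for requiring $e$ to be even.

\begin{lemma}\label{l:noncyclic}
Let $M$ be the quotient of $\Sha(B/F)[p^\infty]$ by its maximal divisible subgroup.
If $M$ is a cyclic $\cO$-module, then $M=0$.
\end{lemma}

\begin{proof}
The formula $(x,y)=\langle x,\mu y\rangle$ defines a perfect pairing on the finite $p$-group $M$.
Let $\sigma\in\Delta$ be the element with $\psi(\sigma)=-1$. By \eqref{e:semilinear},
$\sigma a=\bar a\sigma$ for $a\in\cO$. Since $\lambda$ is defined over $K$ and $\bar\pi=-\pi$,
we have $\sigma\mu=-\mu\sigma$. Thus
\[(\sigma x,\sigma y)=-(x,y).\]
Suppose that $M$ is cyclic. Since $p$ is odd and $\dim M/\pi M\le1$, we can choose a generator
$x$ with $\sigma x=\pm x$. Let $a\in\cO$ satisfy $\bar a=a$. Then
\[(x,ax)=-(\sigma x,a\sigma x)=-(x,ax),\]
and by Lemma \ref{l:mu},
\[(x,\pi ax)=\langle x,\lambda ax\rangle=\langle x,a^\vee\lambda x\rangle
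=\langle ax,\lambda x\rangle=-\langle x,\lambda ax\rangle=-(x,\pi ax).\]
Hence $(x,ax)=(x,\pi ax)=0$. The elements $a$ and $\pi a$ span $\cO\otimes\Z_p$.
So $x$ is orthogonal to $M$, whence $x=0$.
\end{proof}

\begin{proposition}\label{p:one}
Suppose that $\chi\ne0$ and that $\Sel(\rho)$ is spanned by a nonzero class $c\in\Ho^1(K,V)$.
Let $E=E_\rho$, and let $\eta\in\Ho^1(K,A)$ be the image of $c$.
\begin{enumerate}
\item[\rm(a)] The group $\Sel_{p^\infty}(B/F)$ is divisible of corank $p-1$.
\item[\rm(b)] The class $\eta_E$ lies in the maximal divisible subgroup of $\Sha(A/E)$.
\item[\rm(c)] If $\Sha(A/EF)[p^\infty]$ is finite, then $Z_{c,\rho}(K)$ is Zariski dense in
$Z_{c,\rho}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Since $B(F)[\pi]=V^{\G_F}=0$, the $\pi$-torsion subgroup of $\Sel_{p^\infty}(B/F)$ is
$\Sel(\rho)$, which has dimension $1$. Therefore $\Sel_{p^\infty}(B/F)$ is either a nonzero
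finite cyclic $\cO$-module, or is isomorphic to $\cO\otimes\Q_p/\Z_p$. In the first case it
coincides with the module $M$ of Lemma \ref{l:noncyclic}, which is impossible.

(b) By (a), the image of $c$ in $\Sha(B/F)$ lies in a divisible $p$-subgroup. The inclusion
$B\subset R_\rho$ maps it to $\eta_{EF}\in\Sha(A/EF)=\Sha(R_\rho/F)$. Corestricting to $E$, we
find that $e\cdot\eta_E$ lies in a divisible $p$-subgroup of $\Sha(A/E)$. Since $e$ is prime to
$p$, so does $\eta_E$.

(c) As $R_\rho$ is isogenous to $A\times B$, the group $\Sha(B/F)[p^\infty]$ is finite.
By (a), it is trivial, and $B(F)\otimes\Q$ has dimension $1$ over $\Q(\zeta)$.
The class of $Z_{c,\rho}$ in $\Ho^1(K,B)$ is killed by $p$ and vanishes over $F$.
Hence it is trivial.

By \eqref{e:semilinear}, $\Delta$ acts semilinearly on $B(F)\otimes\Q$, and it acts faithfully
on $\Q(\zeta)$. By Galois descent there is a nonzero invariant vector. So $B(K)$ is infinite, and
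by Lemma \ref{l:simple} it is Zariski dense in $B\cong Z_{c,\rho}$.
\end{proof}

\section{Auxiliary primes}\label{s:primes}

We call a finite set $S$ of places of $K$ {\em large} if it contains the archimedean places, the
places above $p$, the places of bad reduction of $A$, and the places ramified in $F$.
For such a set, let $N$ be the maximal abelian extension of $F(\mu_p)$ of exponent $p$ that is
unramified outside $S$. It is a finite solvable Galois extension of $K$. Put $N'=N(V)$. Then
\begin{equation}\label{e:Sp}
\Gal(N'/N)\cong\Sp(V).
\end{equation}

Write $W=\Fp(\psi)$, and let $W^*=\Fp(\omega\psi^{-1})$ be its Cartier dual. Every class in
$\Ho^1(K_S/K,W^*)$ is inflated from $\Gal(N/K)$. We shall use Poitou--Tate duality in the following
form \cite[Theorem I.4.10]{Milne}: for every finite set $S'\supseteq S$, the images of
$\Ho^1(K_{S'}/K,W)$ and $\Ho^1(K_{S'}/K,W^*)$ in the sums over $S'$ of the local cohomology groups
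are exact annihilators of each other.

A place of $K$ is called {\em silent} if it does not divide $p\infty$, is a place of good
reduction, splits completely in $F(\mu_p)$, and has Frobenius acting on $V$ as $-1$.
By Lemma \ref{l:conditions}(e), the behavior of $\chi$ at silent places has no effect on
$\Sel(\rho)$.

\begin{lemma}\label{l:approx}
Let $S$ be large, and let $\chi_v\in\Ho^1(K_v,W)$ be given for $v\in S$. Then there is a class
$\chi\in\Ho^1(K,W)$ with these localizations such that every place outside $S$ at which $\chi$
ramifies is silent.
\end{lemma}

\begin{proof}
By \eqref{e:Sp} and the Chebotarev density theorem, there is a finite set $T$ of silent places,
disjoint from $S$, such that the Frobenius elements at the places above $T$ generate
$\Gal(N/F(\mu_p))$. We claim that the map
\[\Ho^1(K_{S\cup T}/K,W)\to\bigoplus_{v\in S}\Ho^1(K_v,W)\]
is surjective. By duality, an element annihilating its image comes from a class
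$t\in\Ho^1(K_{S\cup T}/K,W^*)$ that vanishes at $T$. In particular, $t$ is unramified outside $S$.
Its restriction to $F(\mu_p)$ is a homomorphism on $\Gal(N/F(\mu_p))$ that kills a set of
generators. Since $[F(\mu_p):K]$ is prime to $p$, we conclude that $t=0$.
\end{proof}

\begin{lemma}\label{l:evaluation}
For any finite subgroup $H\subset\Ho^1(F,V)$, the evaluation homomorphism
\[\G_{N'}\to\Hom(H,V),\qquad h\mapsto\big(s\mapsto s(h)\big),\]
is surjective.
\end{lemma}

\begin{proof}
The element of $\Gal(N'/N)$ that acts on $V$ as $-1$ is central in $\Gal(N'/F)$.
Hence $\Ho^1(N'/F,V)=0$, and no nonzero $s\in H$ vanishes on $\G_{N'}$.
The image of the evaluation homomorphism is a $\G_F$-submodule of $\Hom(H,V)\cong V^{\dim H}$.
Since $V$ is absolutely irreducible, every proper submodule is killed by evaluation at some
nonzero $s\in H$. So the image is not proper.
\end{proof}

The next proposition describes the effect of one new ramified prime.

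\begin{proposition}\label{p:prime}
Let $\rho=(\psi,\chi)$, and let $S$ be a large set outside which $\chi$ is unramified.
Let $a\in\Z/e\Z$, and choose linear forms
\[f_i\colon\Sel(\rho)_i\to\Fp\quad\ \text{for}\ \,i\in\{a,\,1-a\}.\]
Then there is a class $\chi'$, equal to $\chi$ at all places of $S$, such that the Selmer group of
$\rho'=(\psi,\chi')$ has the following properties.
\begin{enumerate}
\item[\rm(a)] It contains
\[H_0=\ker f_a\,\oplus\,\ker f_{1-a}\,\oplus\bigoplus_{i\neq a,\,1-a}\Sel(\rho)_i\,.\]
\item[\rm(b)] The $\Delta$-module $\Sel(\rho')/H_0$ is the direct sum of the characters $\psi^{-i}$,
where $i$ runs over those elements of $\{a,1-a\}$ for which $f_i=0$.
\end{enumerate}
\end{proposition}

Note that, since $e$ is even,
\begin{equation}\label{e:distinct}
\{a,-a\}\cap\{1-a,a-1\}=\varnothing\quad\ \text{in}\ \,\Z/e\Z.
\end{equation}

\begin{proof}
{\bf Step 1: the choice of a Frobenius element.}
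Let $\nu\in\Fp^\times$ have order $e$. By \eqref{e:disjoint} and the surjectivity of $\omega$,
there is $\gamma_0\in\G_K$ with $\psi(\gamma_0)=\omega(\gamma_0)=\nu$. Raising $\gamma_0$ to a power
of $p$ does not change these values. So we may assume that its image in $\Gal(N/K)$ has order prime
to $p$.

Decompose $V$ into $g$ orthogonal hyperbolic planes. Let $\tau\in\GSp(V)$ act on the first plane with
eigenvalues $\nu^a$ and $\nu^{1-a}$, and on each of the others by a matrix of determinant $\nu$ with no
eigenvalue in $\Fp$. Such a matrix exists because $\nu$ is the norm of $p+1$ elements of
$\mathbb F_{p^2}$, at most two of which lie in $\Fp$. The multiplier of $\tau$ is $\nu$.
By \eqref{e:Sp}, after multiplying $\gamma_0$ by an element of $\G_N$ we may assume that $\gamma_0$
acts on $V$ as $\tau$.

All $e$-th roots of unity lie in $\Fp$. Therefore
\[U\ :=\ V/(\tau^e-1)V\ =\ U_a\oplus U_{1-a}\,,\]
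where $U_i$ is a line on which $\tau$ acts by $\nu^i$. Let $\pr_i\colon V\to U_i$ be the projection,
and identify $U_i$ with $\Fp$.

Let $h\in\G_{N'}$ and $\gamma=h\gamma_0$. Then
\[\gamma^e=h\cdot(\gamma_0h\gamma_0^{-1})\cdots(\gamma_0^{e-1}h\gamma_0^{1-e})\cdot\gamma_0^e.\]
For $s\in\Sel(\rho)_i$ we have $s(\gamma_0h\gamma_0^{-1})=\nu^{-i}\tau\,s(h)$. Hence, for
$i\in\{a,1-a\}$,
\[\pr_i s(\gamma^e)=e\cdot\pr_i s(h)+\pr_i s(\gamma_0^e).\]
By Lemma \ref{l:evaluation} we can choose $h$ so that
\begin{equation}\label{e:prescribed}
\pr_i s(\gamma^e)=f_i(s)\quad\ \text{for}\ \,s\in\Sel(\rho)_i\,,\ \,i\in\{a,1-a\}.
\end{equation}
The classes in $\Sel(\rho)$ cut out a finite extension of $N'$, which is Galois over $K$ because
$\Sel(\rho)$ is $\Delta$-stable. By the Chebotarev density theorem, there is a place $\ell\notin S$
having a Frobenius element that agrees with $\gamma$ on this extension. Since $\psi(\gamma)$ has
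order $e$, the place $\ell$ is inert in $F$. Let $w$ be the place of $F$ above it.

\smallskip
{\bf Step 2: the new twist.}
Over $K_\ell$ we have $W\cong\mu_p$ and $W^*\cong\Fp$, and $\mu_p\not\subset K_\ell$.
So $\Ho^1(K_\ell,W)$ is spanned by the ramified class $x$ of a uniformizer, while every class in
$\Ho^1(K_\ell,W^*)$ is unramified. It follows that every $t\in\Ho^1(K_{S\cup\{\ell\}}/K,W^*)$ is
unramified outside $S$, and hence is inflated from $\Gal(N/K)$. The Frobenius at $\ell$ has order prime
to $p$ in this group, so $t$ vanishes at $\ell$.

By duality, there is a class $\chi_1\in\Ho^1(K_{S\cup\{\ell\}}/K,W)$ that vanishes at $S$ and equals $x$
at $\ell$. Put $\chi'=\chi+\chi_1$. By Lemma \ref{l:conditions}(c), the local conditions for $\rho$ and
$\rho'$ agree at all places other than $w$.

\smallskip
{\bf Step 3: the change in the Selmer group.}
Evaluation at $\gamma^e$ identifies $\Lambda_w(\rho)=\Ho^1_\ur(F_w,V)$ with $U$, the generator $\gamma$
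of $\Delta$ acting as $\tau$. Put $T=\Lambda_w(\rho')$. By Lemma \ref{l:conditions}(a) and (d),
\[\Ho^1(F_w,V)=U\oplus T\]
is a decomposition into $\Delta$-stable Lagrangian subspaces. Thus $T$ is dual to $U$, and
$T=T_{-a}\oplus T_{a-1}$. For $i\in\{a,1-a\}$, let $P_i=U_i\oplus T_{-i}$. This is a hyperbolic plane,
whose only isotropic lines are $U_i$ and $T_{-i}$. By \eqref{e:distinct}, each $P_i$ is a sum of
eigenspaces of $\Delta$ in $\Ho^1(F_w,V)=P_a\oplus P_{1-a}$.

Let $H\subset\Ho^1(F,V)$ be the group of classes satisfying the common local conditions at all places
other than $w$, and let $C=\loc_w(H)$. By Poitou--Tate duality over $F$, the subspace $C$ is Lagrangian.
It is also $\Delta$-stable. Hence
\[C=(C\cap P_a)\oplus(C\cap P_{1-a}),\]
and each $C\cap P_i$ is an isotropic line, that is, either $U_i$ or $T_{-i}$.

Now $\loc_w\Sel(\rho)=C\cap U$ and $\loc_w\Sel(\rho')=C\cap T$, and the kernel of $\loc_w$ is the same on
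both Selmer groups. By \eqref{e:prescribed} this kernel is $H_0$, which proves (a).
Again by \eqref{e:prescribed}, we have $U_i\subset C$ if and only if $f_i\neq0$.
Thus $C\cap T$ is the sum of the lines $T_{-i}$ with $f_i=0$, which proves (b).
\end{proof}

\section{Shrinking the Selmer group}\label{s:shrink}

\begin{proposition}\label{p:shrink}
Let $c\in\Ho^1(K,V)$ be nonzero, and let $S$ be a large set outside which $c$ is unramified.
For $v\in S$, let $\rho_v=(\psi|_{\G_{K_v}},\chi_v)$ be given. Assume that
\begin{enumerate}
\item[\rm(i)] $Z_{c,\rho_v}(K_v)\ne\varnothing$ for all $v\in S$, and
\item[\rm(ii)] the integer $\dim\Sel_p(A/F)+\sum_{v\in S}\delta_v(\rho_v)$ is odd.
\end{enumerate}
Then there is a nonzero class $\chi\in\Ho^1(K,\Fp(\psi))$, equal to $\chi_v$ at each $v\in S$, such that
for $\rho=(\psi,\chi)$ we have $\Sel(\rho)=\Fp\cdot c$.
\end{proposition}

\begin{proof}
Add one silent place to $S$, and prescribe a nonzero $\chi_v$ there. This does not affect (i) and (ii),
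and it ensures that all the classes $\chi$ below are nonzero.

Let $\chi$ be given by Lemma \ref{l:approx}. Then $c\in\Sel(\rho)_0$. Indeed, the local conditions hold
above $S$ by (i), at the silent places by Lemma \ref{l:conditions}(e), and elsewhere by
Lemma \ref{l:conditions}(c). The same lemma shows that $\delta_v=0$ for $v\notin S$.
So by (ii) and Lemma \ref{l:parity}(a), the dimension of $\Sel(\rho)$ is odd. Put
\[n_0=\dim\Sel(\rho)_0-1,\qquad n_i=\dim\Sel(\rho)_i\quad\text{for}\ \,i\neq0.\]
These are non-negative integers with even sum. We wish to make all of them zero.

We apply Proposition \ref{p:prime} repeatedly, each time enlarging $S$ to contain the places where the
current $\chi$ ramifies. We use only linear forms $f_i$ such that $f_0(c)=0$ when $0\in\{a,1-a\}$.
Then $c$ remains in the Selmer group. If $n_i>0$, we can choose such a form $f_i$ to be nonzero.
The following two moves are therefore available.

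\smallskip
{\bf Shift.} Suppose that $n_a>0$. Take $f_a\ne0$ and $f_{1-a}=0$. Then $n_a$ decreases by $1$ and
$n_{a-1}$ increases by $1$, and the other $n_i$ do not change.

\smallskip
{\bf Cancellation.} Suppose that $n_0>0$ and $n_1>0$. Take $a=1$, with $f_1\ne0$ and $f_0\ne0$.
Then $n_0$ and $n_1$ both decrease by $1$, and the other $n_i$ do not change.

\smallskip
Think of $n_i$ as a number of counters placed at the position $i\in\Z/e\Z$. By shifts, any counter can be
moved to any position. If there are at least two counters, we move one of them to $0$ and another to $1$,
and cancel them. Since the total number of counters is even, after finitely many steps none are left.
\end{proof}

\section{The parity of the rank in a quadratic extension}\label{s:parity}

To verify condition (ii) of Proposition \ref{p:shrink}, we use a theorem of Morgan.
For a character $\theta\colon\G_K\to\{\pm1\}$, let $A^\theta$ be the quadratic twist of $A$.
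Let $\rk_2$ denote the corank of the $2^\infty$-Selmer group. For a parity place $v$, let $\theta_v^0$
denote the nontrivial character of $\G_{K_v}$ if $v$ is real, and the nontrivial unramified quadratic
character if $v$ is finite.

\begin{theorem}[Morgan]\label{t:Morgan}
Let $\Sigma$ be a finite set of places of $K$ containing the archimedean places, the places above $2$, and
the places of bad reduction. There are functions
$\varepsilon_v\colon\Hom(\G_{K_v},\{\pm1\})\to\{\pm1\}$, for $v\in\Sigma$, such that
\[(-1)^{\rk_2(A/K)+\rk_2(A^\theta/K)}=\prod_{v\in\Sigma}\varepsilon_v(\theta_v)\]
for all $\theta$. If $v$ is a parity place, then $\varepsilon_v(\theta_v^0)=-\varepsilon_v(1)$.
\end{theorem}

The product formula is \cite[Theorem 10.20]{Morgan1}, together with the evaluation of the local terms in
\cite[Section 10]{Morgan1}, which also covers the real places. The places of
Definition \ref{d:parity}(b) are treated in the section of \cite{Morgan2} on parities of $2^\infty$-Selmer
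ranks. Under \Fin, if $\theta\ne1$, the exponent on the left is the rank of $A$ over the quadratic field cut
out by $\theta$.

\begin{corollary}\label{c:odd}
Assume \Fin.
\begin{enumerate}
\item[\rm(a)] If $A$ has a parity place, then \Odd{} holds.
\item[\rm(b)] If \Odd{} holds, then for any $p$ the field $F$ in \Odd{} can be chosen not to be contained in
$K(\mu_p)$.
\end{enumerate}
\end{corollary}

\begin{proof}
A quadratic character can be prescribed arbitrarily at finitely many places. For (a), take two characters that
are equal to $1$ and $\theta_v^0$, respectively, at the parity place $v$, and agree at the other places of
$\Sigma$. One of them gives an odd rank. For (b), keep the local components at $\Sigma$, and require
ramification at a place outside $\Sigma$ that does not divide $p$.
\end{proof}

\section{The period and the index}\label{s:index}

We begin with the unconditional Theorem \ref{thm.main4}, which we restate.

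\begin{theorem}[Theorem \ref{thm.main4}]\label{t:divisible}
Assume \Sur. Suppose that $\Sel_{p^\infty}(A/F)$ has odd corank for some quadratic extension $F/K$ not
contained in $K(\mu_p)$. Then for every $\xi\in\Sha(A/K)$ of period $p^n$ there is an extension $L/K$ of degree
dividing $p^n$, with solvable Galois closure, such that $\xi_L$ lies in the maximal divisible subgroup of
$\Sha(A/L)$.
\end{theorem}

\begin{proof}
For a finite extension $L/K$, let $D(L)$ be the maximal divisible subgroup of $\Sha(A/L)[p^\infty]$.
These subgroups are preserved by restriction. We prove the conclusion for all $\xi\in\Sha(A/K)[p^\infty]$ with
$p^n\xi\in D(K)$, by induction on $n$, allowing $K$ to vary. The case $n=0$ is trivial.

Let $n\ge1$. Subtracting an element of $D(K)$, we may assume that $p^n\xi=0$. By induction we may also assume
that $\eta=p^{n-1}\xi$ is nonzero. Lift $\eta$ to a class $c\in\Sel_p(A/K)$.

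Let $\psi$ be the quadratic character of $F$, so that $e=2$. Take a large set $S$ outside which $c$ is
unramified, and put $\chi_v=0$ for $v\in S$. Condition (i) of Proposition \ref{p:shrink} holds by
Lemma \ref{l:local-points}(a), since $Y_c$ has points everywhere locally. Condition (ii) holds by
Lemma \ref{l:parity}(b). We obtain $\rho=(\psi,\chi)$ with $\chi\ne0$ and $\Sel(\rho)=\Fp\cdot c$.
By Proposition \ref{p:one}(b), the field $E=E_\rho$, of degree $p$, satisfies
\[p^{n-1}\xi_E\in D(E).\]

It remains to check the hypotheses of the theorem over $E$. The Galois closure $EF$ of $E/K$ is dihedral, so the
image of $\G_E$ contains $\Sp(V)$. Since $[E:K]=p$ is prime to $[F(\mu_p):K]$, the character $\omega$ is
surjective on $\G_E$, and the quadratic extension $EF/E$ is not contained in $E(\mu_p)$. Finally, $R_\rho$ is
isogenous to $A\times B_\rho$. By Proposition \ref{p:one}(a),
\[\operatorname{corank}\Sel_{p^\infty}(A/EF)=\operatorname{corank}\Sel_{p^\infty}(A/F)+(p-1),\]
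which is odd. We conclude by applying the induction hypothesis to $\xi_E$.
\end{proof}

\begin{theorem}[Theorem \ref{thm.main1}]\label{t:per=ind}
Assume \Fin{} and \Odd. Let $\xi\in\Sha(A/K)$ be a class of odd period $n$, and assume \Sur{} for every prime $p$
dividing $n$. Then $\xi$ is split by an extension of degree $n$ with solvable Galois closure. In particular,
$\per(\xi)=\ind(\xi)$.
\end{theorem}

\begin{proof}
Let $\xi^{(p)}$ be the $p$-primary component of $\xi$. By \Fin{} and Corollary \ref{c:odd}(b), the hypotheses of
Theorem \ref{t:divisible} hold for each $p$ dividing $n$. By \Fin, the divisible subgroups are trivial.
So $\xi^{(p)}$ is split by an extension $L_p/K$ of degree dividing $\per(\xi^{(p)})$, with solvable Galois closure.
The compositum of the fields $L_p$ splits $\xi$, and its degree divides $n$. By \eqref{e:LT}, the degree is
exactly $n$.
\end{proof}

\begin{theorem}[Theorem \ref{thm.main2}]\label{t:general}
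Assume \Fin. Let $\xi\in\Ho^1(K,A)$ be a class of odd period that vanishes at some parity place $v_0$, and assume
\Sur{} for every prime $p$ dividing $\per(\xi)$. Then
\[\ind(\xi)\ \big|\ \per(\xi)\cdot\lcm_v\ind(\xi_v).\]
\end{theorem}

\begin{proof}
Taking tensor products of splitting fields, we see that $\ind(\xi)$ divides the product of the indices of the
primary components of $\xi$. So we may assume that $\per(\xi)$ is a power of $p$. By \eqref{e:LT}, the index of
$\xi$ and its local indices are then powers of $p$. Write $p^b=\lcm_v\ind(\xi_v)$.

Let $S_1$ be the finite set of places with $\xi_v\ne0$. They are all non-archimedean. For $v\in S_1$, choose a
splitting field $M_v/K_v$ of $\xi_v$ whose degree has $p$-part $\ind(\xi_v)$. After an unramified extension, we may
assume that $[M_v:K_v]=p^bm_v$ with $m_v$ prime to $p$. Put $m=\prod m_v$ and $d=p^bm$.

Choose a finite place $v_1\notin S_1\cup\{v_0\}$ that is unramified in $K(V)$. By weak approximation and Krasner's
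lemma, there is an extension $K'/K$ of degree $d$ that is totally ramified at $v_1$, splits completely at $v_0$, and
satisfies
\[K'\otimes_KK_v\cong M_v^{\,m/m_v}\quad\ \text{for}\ \,v\in S_1.\]
Then $\xi_{K'}\in\Sha(A/K')$. The condition at $v_1$ gives $K'\cap K(V)=K$, so \Sur{} holds over $K'$.
The places above $v_0$ are parity places, so \Odd{} holds over $K'$ by Corollary \ref{c:odd}(a).
By Theorem \ref{t:per=ind}, the class $\xi_{K'}$ is split by an extension of $K'$ of degree dividing $\per(\xi)$.
Thus $\ind(\xi)$ divides $p^bm\cdot\per(\xi)$. Being a power of $p$, it divides $p^b\cdot\per(\xi)$.
\end{proof}

\section{The Hasse principle for generalized Kummer varieties}\label{s:Hasse}

So far we have used only the case $e=2$. A local point of $\Kum_c$ may require a local character $\psi_v$ of any
order dividing $p-1$, and so we now take $e=p-1$.

\begin{lemma}\label{l:GW}
Let $\Sigma$ be a finite set of places of $K$, and let $\psi_v\colon\G_{K_v}\to\Fp^\times$ be given for
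$v\in\Sigma$. Suppose that one of the $\psi_v$ has order $p-1$, and that $\psi_v\in\{1,\omega\}$ for all
$v\in\Sigma$ dividing $2$. Then there is a character $\psi\colon\G_K\to\Fp^\times$ with these localizations.
\end{lemma}

\begin{proof}
Put $m=p-1$. By the Grunwald--Wang theorem \cite[Theorem X.5]{AT}, the character $\psi$ exists unless we are in the
special case. In that case $8$ divides $m$, and $\psi$ exists provided that $\prod_{v\in S_0}\psi_v(\alpha_0)=1$.
Here $S_0\subset\Sigma$ is a certain set of places dividing $2$, and $\alpha_0$ is a certain element of
$(K^\times)^{m/2}$. The character $\omega^{m/2}$ cuts out $K(\sqrt p)$. Since $p\equiv1\pmod8$, it is trivial at the
places dividing $2$. So $\psi_v(\alpha_0)=1$ for all $v\in S_0$.
\end{proof}

\begin{theorem}[Theorem \ref{thm.main3}]\label{t:Hasse}
Assume \Fin{} and \Sur. Let $c\in\Ho^1(K,A[p])$ be nonzero, and assume that $Y_c(K_{v_0})\ne\varnothing$ for some
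parity place $v_0$. If $v_0$ is real, assume also that $p\equiv3\pmod4$. If $\Kum_c(K_v)\neq\varnothing$ for every
place $v$, then $\Kum_c(K)$ is Zariski dense in $\Kum_c$.
\end{theorem}

\begin{proof}
Let $S_1$ be the finite set of places $v$ with $Y_c(K_v)=\varnothing$. These places are non-archimedean, because
$p$ is odd. For $v\in S_1$, Lemma \ref{l:local-points}(b) gives $\rho_v=(\psi_v,\chi_v)$ with
$Z_{c,\rho_v}(K_v)\ne\varnothing$.

Choose a finite place $v_1\notin S_1\cup\{v_0\}$, not dividing $2p$, whose residue field has order congruent to $1$
modulo $p-1$. Let $\psi_{v_1}$ be a totally ramified character of order $p-1$. Let $\Sigma$ be a finite set containing
$S_1$, $v_0$, $v_1$, the places dividing $2p\infty$, the places of bad reduction, and the places where $c$ ramifies.
For $v\in\Sigma$ outside $S_1\cup\{v_0,v_1\}$, put $\psi_v=1$.

At $v_0$ we consider two choices. The first is $\psi_{v_0}=1$. The second is an unramified character of order $p-1$
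if $v_0$ is finite, and the character of order $2$ if $v_0$ is real. In the second case
$\psi_{v_0}^{(p-1)/2}=\theta_{v_0}^0$; for real $v_0$ this uses $p\equiv3\pmod4$.

For each choice, Lemma \ref{l:GW} gives a global character $\psi$. Because of the ramification at $v_1$, it has order
$p-1$, and its field $F$ satisfies \eqref{e:disjoint}. Let $F_2$ be the quadratic subfield of $F$. In the rational
representation $A(F)\otimes\Q$ of $\Gal(F/K)$, the characters of order greater than $2$ occur in conjugate pairs.
So by \Fin{} and Lemma \ref{l:parity}(b),
\[\dim\Sel_p(A/F)\equiv\rk A(F)\equiv\rk A(F_2)\pmod2.\]
By Theorem \ref{t:Morgan}, the two choices at $v_0$ give opposite parities of $\rk A(F_2)$. On the other hand, the
integers $\delta_v(\rho_v)$ for $v\in S_1$ are the same for both choices. We can thus fix $\psi$ so that
\begin{equation}\label{e:odd}
\dim\Sel_p(A/F)+\sum_{v\in S_1}\delta_v(\rho_v)\quad\text{is odd.}
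\end{equation}

Let $S$ be the union of $\Sigma$ and the set of places ramified in $F$. For $v\in S\smallsetminus S_1$, put $\chi_v=0$.
Then $\delta_v(\rho_v)=0$, and $Z_{c,\rho_v}(K_v)\ne\varnothing$ by Lemma \ref{l:local-points}(a). Together with
\eqref{e:odd}, this shows that Proposition \ref{p:shrink} applies. We obtain $\rho=(\psi,\chi)$ with $\chi\neq0$ and
$\Sel(\rho)=\Fp\cdot c$. By Proposition \ref{p:one}(c), the $K$-points of $Z_{c,\rho}$ are Zariski dense.
Their images under the dominant map \eqref{e:dominant} are Zariski dense in $\Kum_c$.
\end{proof}

\begin{corollary}\label{c:criterion}
Assume \Fin{} and \Sur. Let $Y$ be a torsor under $A$ of period $p$ with $Y(K_{v_0})\ne\varnothing$, where $v_0$ is as
in Theorem \ref{t:Hasse}. Then $Y$ has a closed point of degree $p$ if and only if $\Kum_c$ has points everywhere locally
for one of the finitely many classes $c\in\Ho^1(K,A[p])$ that lift the class of $Y$.
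\end{corollary}

\begin{proof}
The lifts form a coset of the finite group $A(K)/p$, and all of them are nonzero. If $\Kum_c$ has points everywhere
locally, then $\Kum_c^\circ(K)\neq\varnothing$ by Theorem \ref{t:Hasse}. This gives a Galois-stable set of $p$ points of
$Y$. Since the period is $p$, this set is a single orbit.

Conversely, let $Y=Y_c$ have a closed point of degree $p$, and let $s\in A(K)$ be the sum of its geometric points.
Choose $s'\in A(\ov K)$ with $ps'=s$, and put $c'(\gamma)=c(\gamma)+\gamma s'-s'$. Translation by $-s'$ is a
$K$-isomorphism $Y_c\to Y_{c'}$, and it takes our closed point to one with sum $0$. Hence $\Kum_{c'}^\circ(K)\ne\varnothing$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} E.~Artin and J.~Tate, {\em Class field theory}, AMS Chelsea Publishing, Providence, RI, 2009.

\bibitem{Beauville} A.~Beauville, {\em Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle},
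J. Differential Geom. {\bf 18} (1983), 755--782.

\bibitem{BR} M.~Borovoi and Z.~Reichstein, with appendices by M.~Borovoi and P.~Gille, {\em The power operation in the
Galois cohomology of a reductive group over a global field}, arXiv:2403.07659.

\bibitem{Cassels4} J.\,W.\,S.~Cassels, {\em Arithmetic on curves of genus $1$. IV. Proof of the Hauptvermutung},
J. Reine Angew. Math. {\bf 211} (1962), 95--112.

\bibitem{Cassels5} J.\,W.\,S.~Cassels, {\em Arithmetic on curves of genus $1$. V. Two counterexamples},
J. London Math. Soc. {\bf 38} (1963), 244--248.

\bibitem{CW} M.~\c{C}iperiani and A.~Wiles, {\em Solvable points on genus one curves}, Duke Math. J. {\bf 142} (2008),
381--464.

\bibitem{Clark} P.\,L.~Clark, {\em The period-index problem in WC-groups II: abelian varieties}, arXiv:math/0406135.

\bibitem{CS} P.\,L.~Clark and S.~Sharif, {\em Period, index and potential $\Sha$}, Algebra Number Theory {\bf 4} (2010),
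151--174.

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and A.\,N.~Skorobogatov, {\em Hasse principles from BSD for small Selmer corank},
arXiv:2612.02859.

\bibitem{Flach} M.~Flach, {\em A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. {\bf 412} (1990),
113--127.

\bibitem{Hall} C.~Hall, {\em An open-image theorem for a general class of abelian varieties}, Bull. Lond. Math. Soc.
{\bf 43} (2011), 703--711.

\bibitem{HS} Y.~Harpaz and A.\,N.~Skorobogatov, {\em Hasse principle for Kummer varieties}, Algebra Number Theory
{\bf 10} (2016), 813--841.

\bibitem{Kolyvagin} V.\,A.~Kolyvagin, {\em Euler systems}, in: The Grothendieck Festschrift, Vol.~II, Birkh\"auser,
Boston, 1990, 435--483.

\bibitem{LSTX} A.~Landesman, A.~Swaminathan, J.~Tao and Y.~Xu, {\em Surjectivity of Galois representations in rational
families of abelian varieties}, Algebra Number Theory {\bf 13} (2019), 995--1038.

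\bibitem{LT} S.~Lang and J.~Tate, {\em Principal homogeneous spaces over abelian varieties}, Amer. J. Math. {\bf 80}
(1958), 659--684.

\bibitem{MR1} B.~Mazur and K.~Rubin, {\em Finding large Selmer rank via an arithmetic theory of local constants},
Ann. of Math. (2) {\bf 166} (2007), 579--612.

\bibitem{MR2} B.~Mazur and K.~Rubin, {\em Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math.
{\bf 181} (2010), 541--575.

\bibitem{Milne} J.\,S.~Milne, {\em Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem{Morgan1} A.~Morgan, {\em Quadratic twists of abelian varieties and disparity in Selmer ranks}, Algebra Number
Theory {\bf 13} (2019), 839--899.

\bibitem{Morgan2} A.~Morgan, {\em Hasse principle for Kummer varieties in the case of generic $2$-torsion},
arXiv:2309.02374.

\bibitem{ONeil} C.~O'Neil, {\em The period-index obstruction for elliptic curves}, J. Number Theory {\bf 95} (2002),
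329--339.

\bibitem{PS} B.~Poonen and M.~Stoll, {\em The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. (2)
{\bf 150} (1999), 1109--1149.

\bibitem{SSD} A.\,N.~Skorobogatov and P.~Swinnerton-Dyer, {\em $2$-descent on elliptic curves and rational points on
certain Kummer surfaces}, Adv. Math. {\bf 198} (2005), 448--483.

\bibitem{Zywina} D.~Zywina, {\em An explicit Jacobian of dimension $3$ with maximal Galois action}, arXiv:1508.07655.

\end{thebibliography}

\end{document}
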